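# Uncomputability of the Secrecy Rate Region of the Two-User Gaussian MIMO Broadcast Channel with an Eavesdropper

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study a multiple-antenna source that sends a common message and two private messages to two receivers over Gaussian channels, while one eavesdropper listens. The capacity region is known when either the common message or the eavesdropper is absent. We prove that it is uncomputable when both are present. We first consider a family of channels with a weak eavesdropper and determine the tradeoff between common secrecy rate and power, to second order in the eavesdropper's gain. The achievable scheme combines zero forcing with random binning on a subspace of a block of channel uses. The converse holds for arbitrary, not necessarily Gaussian, codes. We then show that optimizing the subspace is as hard as the halting problem. Finally, we conclude that no algorithm approximates the secrecy capacity to within any fixed number of bits, even for rational channel matrices and a total power constraint.

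## I. Introduction

Shannon [1] formulated secrecy as statistical independence between a message and an adversary's observation. Wyner [2] showed that channel noise can take the place of a secret key, and Csiszár and Körner [3] solved the problem for one receiver and one arbitrary eavesdropper. The scalar Gaussian case was evaluated in [4], and the Multiple-Input Multiple-Output (MIMO) case in [5], [6].

Bagherikaram, Motahari and Khandani [7] studied the two-receiver Broadcast Channel with an Eavesdropper (BCE). They gave an inner bound for one common and two private confidential messages. For private messages, they found the capacity regions of the degraded and the scalar Gaussian channels. The private-message region of the Gaussian MIMO BCE was determined in [8], [9]. Without an eavesdropper, the Gaussian MIMO region with all three messages was determined by Geng and Nair [10]. Each of these Gaussian answers is an optimization over finitely many covariance matrices.

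The remaining case combines a common message with an eavesdropper. It contains the compound wire-tap channel [11] with two legitimate receivers. Chia and El Gamal [12] gave an achievable rate based on indirect decoding and Marton coding, which is optimal when both receivers are less noisy than the eavesdropper. Other ordered and parallel models are solved in [11], [13], [14].

In this paper, we show that this case has no computable solution. Two receivers and one eavesdropper suffice, and the results above show that neither number can be lowered. In our channels the receivers do not interfere with each other, and the eavesdropper is weak. The source only has to decide which subspace of a block to expose to the eavesdropper. The main difficulty is the converse: we must extract such a subspace from an arbitrary code, with an error that does not depend on the block length.

Undecidability is already known for finite-state channels [15] and for network coding [16]. The closest work is that of Wydaeghe [17], who proved uncomputability for Gaussian networks with many relays and for Gaussian interference channels with many users. As in [17], we start from the theorem MIP\*=RE [18] and represent measurements by signal subspaces. In [17], orthogonality is enforced by interference among many separate senders. Our channel has one sender, so all the constraints must be encoded in a single leakage term and the power constraint.

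We also use the game graph and the rounding of approximate measurements found in [19]. The block-length-one version of our matrix problem appears in a different context in [20]. Our converse uses the relation between mutual information and minimum mean-square error [21], and the martingales of Föllmer and Eldan [22], [23]. Its pigeonhole steps are in the spirit of [24].

The model is given in Section II. Section III treats the weak eavesdropper, and Section IV studies the resulting matrix problem. Section V contains the main theorem, and Section VI concludes. The theorems are proved in the appendices.

## II. Preliminaries

Logarithms are natural. We write $|x|$ for the Euclidean norm, and $\|A\|_1$ and $\|A\|_2$ for the trace and Frobenius norms. The distance from $A$ to a set $\mathcal K$ in these norms is $\operatorname{dist}_p(A,\mathcal K)$, $p=1,2$. A projection is a real symmetric idempotent matrix. A block of $n$ vectors in $\mathbb R^d$ is regarded as one vector in $\mathbb R^d\otimes\mathbb R^n$. A $d\times d$ matrix $A$ acts on it as $A\otimes I_n$, which we again denote by $A$.

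One use of the Gaussian MIMO BCE is described by

$$Y_1=H_1X+N_1,\qquad Y_2=H_2X+N_2,\qquad Z=H_3X+N_3 .$$

The matrices are fixed and known to everyone. The noises are independent standard Gaussian vectors, independent over time. A stochastic encoder maps independent uniform messages $W_0,W_1,W_2$, of rates $R_0,R_1,R_2$, to $n$ inputs. Receiver $j$ must decode $(W_0,W_j)$. The time average of $E[X^T\Gamma X]$ is at most $P$, where $\Gamma$ is positive definite. The choice $\Gamma=I$ is the total power constraint.

**Definition 1.** A triple $(R_0,R_1,R_2)$ is achievable if, for every $\epsilon>0$ and all large $n$, some code has error probability at most $\epsilon$ and satisfies $I(W_0,W_1,W_2;Z^n)\le n\epsilon$. The secrecy capacity region is the closure of the set of achievable triples. The secrecy capacity $C_s(P)$ is the largest $R_0$ such that $(R_0,0,0)$ lies in this region.

**Lemma 1.** *(i) From rational $H_1,H_2,H_3,\Gamma$ one can compute a rational channel that has the same function $C_s$ under the total power constraint. (ii) With total power $mP$, the secrecy capacity of $m$ parallel copies of a channel is $mC_s(P)$.*

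*Proof.* (i) Diagonalize $\Gamma^{-1}$ by a rational congruence, and write each diagonal entry $p/q$ as a sum of $pq$ copies of $q^{-2}$. This gives a rational rectangular matrix $T$ with $TT^T=\Gamma^{-1}$. Use the channel matrices $H_jT$. An input $x'$ acts as $x=Tx'$, and $x^T\Gamma x\le|x'|^2$ because $T^T\Gamma T$ is a projection. Every $x$ is obtained with equality from $x'=T^T\Gamma x$.

(ii) One use of the parallel channel is $m$ uses of the original channel. ∎

## III. Secrecy Capacity with a Weak Eavesdropper

In this section, we introduce the channels used in the reduction. Fix an integer $d$ and a rational symmetric $d\times d$ matrix $L$. For an integer $k$, put

$$H=\operatorname{diag}(1,2,\dots,d),\qquad s=2^{-8k}.$$

The input is $X=(X_1,X_2)\in\mathbb R^{2d}$. With $S=X_1+X_2$, the outputs are

$$Y_1=X_1+N_1,\qquad Y_2=X_2+N_2,\qquad Z=\sqrt s\,HS+N_3, \tag{1}$$

and power is measured by

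$$X^T\Gamma X=\frac14|X|^2-\frac s2|HS|^2-\frac{s^2}2S^TLS. \tag{2}$$

All coefficients are rational, and $\Gamma$ is positive definite for large $k$.

Let $\mathcal K_n$ be the set of symmetric $nd\times nd$ matrices $\Lambda$ with $0\preceq\Lambda\preceq I$. For any $nd\times nd$ matrix $K$, define

$$F(K)=\frac1n\left(\|HKH\|_2^2+\operatorname{tr}LK\right),\qquad \nu(L)=\sup_{n\ge1}\ \max_{\Lambda\in\mathcal K_n}F(\Lambda). \tag{3}$$

Since $F$ is convex, each maximum is attained at a projection. Also $\nu(L)\ge F(0)=0$.

**Theorem 1.** *There is a constant $c$, computable from $(d,L)$, such that for all $k\ge c$ the channel (1)–(2) satisfies*

$$\left|\ \sup_{P\ge0}\{2C_s(P)-P\}-d\left(\log2-\tfrac12\right)-s^2\nu(L)\ \right|\le c\,s^2k^{-1/8}.$$

*The same estimate holds when the supremum is restricted to $0\le P\le d$.*

The proof is given in Appendix A.

**Remark 1.** Let $\Lambda$ be a projection. On its kernel, the source sends $X_2=-X_1$, which cancels at the eavesdropper. On its range, the source sends independently randomized codewords that carry the same message, as in [12]. Each receiver then pays for half of the information that reaches the eavesdropper. The second term of (2) offsets this information to first order in $s$, and (3) is what remains.

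## IV. The Subspace Allocation Problem

In this section, we show that the supremum over block lengths in (3) cannot be evaluated. Write $\operatorname{tr}_n=\frac1n\operatorname{tr}$ for $n\times n$ matrices. A *measurement* is a family of projections that sum to the identity. We use the following form of MIP\*=RE.

**Fact 1** (Ji, Natarajan, Vidick, Wright and Yuen [18]). *From a Turing machine one can compute a finite set $\mathcal Q$, an integer $m$, and a set $\mathcal L$ of pairs $\{(x,a),(y,b)\}$, with $x\ne y$ in $\mathcal Q$ and $a,b\in\{1,\dots,m\}$, with the following properties.*

1. *If the machine halts, then in some finite dimension there are measurements $(P_{x,a})_{a\le m}$, $x\in\mathcal Q$, with $P_{x,a}P_{y,b}=0$ for every pair in $\mathcal L$.*
2. *If it does not halt, then all measurements in every dimension $n$ satisfy $\sum_{\mathcal L}\operatorname{tr}_n(P_{x,a}P_{y,b})\ge\frac12$.*

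Here $\mathcal Q$ is the disjoint union of the two players' question sets, and $\mathcal L$ lists the losing answers to question pairs of positive probability. The passage from the strategies of [18] to real matrices on a common space is written out in [17, Section 4].

**Theorem 2.** *From a Turing machine one can compute $d$, a rational symmetric $d\times d$ matrix $L$, and rationals $\nu_0<\nu_1$, such that $\nu(L)\ge\nu_1$ if the machine halts and $\nu(L)\le\nu_0$ otherwise.*

The proof is given in Appendix B.

**Remark 2.** Because the gains in $H$ are distinct, a good projection is nearly block diagonal. It therefore defines $d$ projections on $\mathbb R^n$. The off-diagonal entries of $L$ couple chosen pairs of them.

## V. Uncomputability of the Capacity Region of the Gaussian MIMO BCE

In this section, we state the main result. An *instance* consists of rational matrices $H_1,H_2,H_3$ and a rational total power $P$.

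**Theorem 3.** *For the Gaussian MIMO BCE with two receivers and one eavesdropper:*

1. *For no constant $c_0$ is there an algorithm that returns $C_s(P)$ to within $c_0$ on every instance.*
2. *No algorithm lists, on every instance, rational upper bounds whose infimum is $C_s(P)$.*

*In particular, the secrecy capacity region is uncomputable.*

The proof is given in Appendix C.

**Remark 3.** Every computable inner bound falls short of capacity by arbitrarily many bits on some channels. This applies to the Gaussian evaluation of the scheme of [12] over blocks of any length that is computable from the instance. Every computable outer bound is likewise loose by arbitrarily many bits.

**Remark 4.** The number of antennas grows with the instance. Theorem 3 makes no claim about a fixed number of antennas, or about one receiver with two eavesdroppers.

## VI. Conclusion

We considered the two-user Gaussian MIMO broadcast channel with an eavesdropper and a common confidential message. For a family of weak eavesdroppers, we proved that zero forcing with subspace binning is optimal to second order among all codes. The second-order coefficient encodes the halting problem. Hence the covariance formulas that hold without the common message, or without the eavesdropper, have no computable extension to the full model.

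## Appendix A: Proof of Theorem 1

In this appendix and in Appendix D, implied constants are computable from $(d,L)$. They do not depend on $k$, the block length, or the code. We take $k$ larger than such a constant.

*Achievability:* Fix a projection $\Lambda\in\mathcal K_n$ of rank $r$, and treat $n$ channel uses as one symbol. Let $U\sim\mathcal N(0,I-\Lambda)$ and $V_1,V_2\sim\mathcal N(0,\Lambda)$ be independent. Set

$$X_1=U+V_1,\qquad X_2=-U+V_2,$$

and define

$$\rho=I(V_1,V_2;Z)=\tfrac12\log\det(I+2sH\Lambda H)=s\operatorname{tr}(H^2\Lambda)-s^2\|H\Lambda H\|_2^2+O(s^3n).$$

Note that $\rho\le sd^2r$. If $r=0$ or $r=nd$, the empty layer below is omitted.

1) *Codebook Generation:* Split the message into $W'$ and $W''$, with rates per symbol

$$R'=\tfrac{nd-r}2\log2-\epsilon,\qquad R''=\tfrac r2\log2-\tfrac\rho2 .$$

Let $J_1,J_2$ be dummy indices, each of rate $\rho/2-\epsilon$. Draw independent codewords $u(w')$, $v_1(w'',j_1)$ and $v_2(w'',j_2)$ of $\ell$ symbols, i.i.d. from the above laws.

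2) *Encoding:* Choose $J_1,J_2$ uniformly and independently, and send $(u+v_1,\,-u+v_2)$.

3) *Decoding:* Receiver $j$ decodes $W'$ from $(I-\Lambda)Y_j$, and $(W'',J_j)$ from $\Lambda Y_j$. Both rates are below the capacities of these Gaussian channels.

4) *Equivocation Calculation:* Independence and symmetry give $I(V_1;Z|V_2)=I(V_2;Z|V_1)\ge\rho/2$. The dummy rates thus lie inside the eavesdropper's multiple-access region, so it could decode $(J_1,J_2)$ if it knew $W=(W',W'')$. With $\mathcal C$ denoting the codebook, Fano's inequality gives

$$I(W;Z^\ell|\mathcal C)=I(W,J_1,J_2;Z^\ell|\mathcal C)-I(J_1,J_2;Z^\ell|W,\mathcal C)\le2\ell\epsilon+o(\ell).$$

By Markov's inequality, at least a third of the codebooks leak at most $4\ell\epsilon$ when $\ell$ is large. Over the random codebook, the error probability tends to zero in probability, and the average power per channel use tends in probability to

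$$P=\frac d2-\frac sn\operatorname{tr}(H^2\Lambda)-\frac{s^2}n\operatorname{tr}(L\Lambda)\in(0,d].$$

A vanishing excess of power is removed by appending silent channel uses. Letting $\epsilon\to0$ gives

$$2C_s(P)-P\ge d\log2-\frac\rho n-P=d\left(\log2-\tfrac12\right)+s^2F(\Lambda)+O(s^3).$$

Taking the supremum over $n$ and $\Lambda$ proves the lower bound.

*Converse:* Let $R$ be achievable with power $P$. Since $\nu(L)\ge0$, we may assume that $2R-P\ge d(\log2-\frac12)$. From now on, $X,Y_j,Z$ denote whole blocks of length $n$, and $W$ is the message. Choose a code with

$$nR\le I(W;Y_j)+s^3n\quad(j=1,2),\qquad I(W;Z)\le s^3n.$$

Define

$$D_j=D\big(P_{Y_j}\|\mathcal N(0,2I)\big)\quad(j=1,2),\qquad D_3=D\big(P_Z\|\mathcal N(0,I)\big),\qquad J=I(Y_1;Y_2|W).$$

Expanding the divergences gives

$$I(X;Y_j)=\tfrac{nd}2\left(\log2-\tfrac12\right)+\tfrac14E|X_j|^2-D_j,\qquad I(X;Z)=\tfrac s2E|HS|^2-D_3. \tag{4}$$

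The rate is bounded as follows:

$$\begin{aligned}
2nR&\le\sum_{j=1}^2\big[I(X;Y_j)-I(X;Y_j|W)\big]+2s^3n\\
&\overset{(a)}=I(X;Y_1)+I(X;Y_2)-I(X;Y_1,Y_2|W)-J+2s^3n\\
&\overset{(b)}\le I(X;Y_1)+I(X;Y_2)-I(X;Z|W)-J+2s^3n\\
&\overset{(c)}\le I(X;Y_1)+I(X;Y_2)-I(X;Z)-J+3s^3n.
\end{aligned}$$

Here $(a)$ uses the independence of $N_1$ and $N_2$. Step $(b)$ holds because $Z$ is a degraded version of $Y_1+Y_2$ when $2sd^2\le1$, and $(c)$ uses secrecy. Substituting (2) and (4), we obtain

$$0\le n\left[2R-P-d\left(\log2-\tfrac12\right)\right]\le D_3+\tfrac{s^2}2E[S^TLS]-D_1-D_2-J+3s^3n. \tag{5}$$

We introduce three auxiliary observations, driven by standard Brownian motions that are independent of each other and of everything else:

$$O_\tau=\tau X_1+B_\tau,\qquad Z_\sigma=\sigma HS+B'_\sigma,\qquad T_t=tX+B''_t .$$

As a channel from $X$, the observation $Z_s/\sqrt s$ coincides with $Z$. By (4) and Lemma 6(i),

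$$D_3=\frac12\int_0^sE\big|E[HS|Z_\sigma]\big|^2d\sigma. \tag{6}$$

Lemma 5(ii), with a constant auxiliary variable, gives $E|X|^2=O(n+D_1+D_2)$. Since $I(X;Z_\sigma)\le\frac\sigma2E|HS|^2$, Lemma 5(i) and (6) give $D_3=O\big(s^2n+s(D_1+D_2)\big)$. Inserting these bounds in (5) yields

$$D_1+D_2+D_3+J=O(s^2n),\qquad E|X|^2=O(n). \tag{7}$$

It remains to bound the first two terms on the right side of (5). The first lemma shows that (7) forces the second moments to resemble those of the achievable scheme, where $E[X_1S^T]=\Lambda$.

**Lemma 2.** *Let $Q$ be generated from $(W,X)$ with fresh randomness, and suppose that $I(Q;W,X)=O(2^{-10k}n)$. Then*

$$E\operatorname{dist}_1\big(E[X_1S^T|Q],\mathcal K_n\big)=O(2^{-k/2}n).$$

*Proof.* Put $\delta=2^{-9k}$. Since $O_\delta$ is a degraded version of $Y_1$,

$$I(O_\delta;Y_2|W,Q)\le J+I(Q;X|W)=O(2^{-10k}n).$$

The left side equals $I(X_1;O_\delta|W,Q)-I(X_1;O_\delta|W,Q,Y_2)$. By Lemma 6(i), there is therefore a $\tau\le\delta$ for which $U=(W,Q,O_\tau)$ and $M_j=E[X_j|U]$ satisfy

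$$E\big|E[X_1|U,Y_2]-M_1\big|^2=O(2^{-k}n). \tag{8}$$

A law with mean $\mu$ has divergence at least $|\mu|^2/2$ from $\mathcal N(0,I)$. Applying this to $Z$ given $U$,

$$\begin{aligned}
\tfrac s2E|H(M_1+M_2)|^2&\le D_3+I(U;Z)\\
&\le D_3+I(W;Z)+I(Q;X|W)+\tfrac\delta2E|X_1|^2=O(2^{-9k}n).
\end{aligned}$$

Since $H\succeq I$, this gives

$$E|M_1+M_2|^2=O(2^{-k}n). \tag{9}$$

The noise $N_2$ is independent of $(X,U)$, so

$$\begin{aligned}
E[X_1S^T|Q]={}&E[\operatorname{Cov}(X_1|U)\,|\,Q]+E[M_1(M_1+M_2)^T|Q]\\
&+E\big[(E[X_1|U,Y_2]-M_1)Y_2^T\,\big|\,Q\big].
\end{aligned}$$

By (8), (9) and the Cauchy–Schwarz inequality, the last two terms have expected trace norm $O(2^{-k/2}n)$. The first term lies between $0$ and $E[X_1X_1^T|Q]$. Its distance from $\mathcal K_n$ is thus at most $\|E[X_1X_1^T|Q]-I\|_1$, whose expectation is $O(2^{-5k}n)$ by Lemma 5(ii). ∎

We need the same structure given $(O_\tau,Z_\sigma)$, but this pair carries too much information for Lemma 2. We use the fact that two independent observations of strength $t$ share only $O(t^2n)$ nats.

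**Lemma 3.** *For all $\tau\le2^{-6k}$ and $\sigma\le s$,*

$$E\operatorname{dist}_1\big(\operatorname{Cov}(X_1,S|O_\tau,Z_\sigma),\mathcal K_n\big)=O(k^{-1/2}n).$$

*Proof.* For $1\le i\le k+1$, let $t_i=2^{i-6k}$ and $\Sigma_i=E[XX^T|T_{t_i}]$. These matrices form a martingale. Write $\Sigma_i=\Sigma_i'+\Sigma_i''$, where $\Sigma_i''$ is the spectral part with eigenvalues above $4$. Lemma 5(iii) and (7) give $E\|\Sigma_i''\|_1=O(2^{-5k}n)$. Since $E\operatorname{tr}[\Sigma_i'(\Sigma_{i+1}-\Sigma_i)]=0$,

$$E\|\Sigma'_{i+1}-\Sigma'_i\|_2^2=E\|\Sigma'_{i+1}\|_2^2-E\|\Sigma'_i\|_2^2+O(2^{-5k}n).$$

The sum over $i\le k$ is $O(n)$, so one term is $O(n/k)$. For this index,

$$E\|\Sigma_{i+1}-\Sigma_i\|_1=O(k^{-1/2}n).$$

Put $t=t_i$, $T=T_t$ and $T'=T_{2t}-T_t$. Given $X$, the vectors $T$ and $T'$ are i.i.d., and $\Sigma_{i+1}$ is a symmetric function of them. Hence the function $f$ defined by $f(T)=E[X_1S^T|T]$ satisfies

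$$E\|f(T)-f(T')\|_1=O(k^{-1/2}n). \tag{10}$$

By Lemmas 6(i) and 5(i),

$$I(T;T')=I(X;T)-I(X;T|T')\le\tfrac t2E\big|E[X|T_{2t}]\big|^2=O(t^2n)=O(2^{-10k}n).$$

Now generate $Q$ from $T$ alone, using the conditional law of $T'$ given $T$. Then $(T,Q)$ has the law of $(T,T')$, and $I(Q;W,X)\le I(T;T')$. Thus Lemma 2 applies to $Q$. Moreover, $E[X_1S^T|Q]=E[f(T)|Q]$. Using (10), we get

$$\begin{aligned}
E\operatorname{dist}_1(f(T),\mathcal K_n)&=E\operatorname{dist}_1(f(Q),\mathcal K_n)\\
&\le E\|f(Q)-f(T)\|_1+E\operatorname{dist}_1\big(E[X_1S^T|Q],\mathcal K_n\big)=O(k^{-1/2}n).
\end{aligned}$$

Since $\tau+2d^2\sigma\le t$, the pair $(O_\tau,Z_\sigma)$ is a degraded version of $T$. The distance from $\mathcal K_n$ is convex, so the same bound holds for $E[X_1S^T|O_\tau,Z_\sigma]$. Subtracting the product of the conditional means changes the expected distance by $O(2^{-6k}n)$, by Lemma 5(i). ∎

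The function $F$ is quadratic, so closeness in trace norm is not enough: a few large singular values could still increase $F$. The next proof chooses $\tau$ so that they are negligible.

**Lemma 4.** *For $j=1,2$,*

$$\int_0^sE\big|H\,E[X_j|Z_\sigma]\big|^2d\sigma+\frac{s^2}2E[X_j^TLS]\le\frac{s^2n}2\left(\nu(L)+O(k^{-1/8})\right).$$

*Proof.* By the symmetry of the model, it suffices to treat $j=1$. Given $(O_\tau,Z_\sigma)$, let $m(\tau,\sigma)$ be the mean of $X_1$. Let $K_1$, $K_S$ and $K$ be the covariance of $X_1$, the covariance of $S$, and their cross-covariance. For a random quantity $\xi_\sigma$, write

$$\langle\xi\rangle=\frac2{s^2}\int_0^s(s-\sigma)\,E\xi_\sigma\,d\sigma .$$

This is an average with respect to a probability measure.

*Step 1: a martingale.* Let $M(\tau,\sigma)=(1+\tau)m(\tau,\sigma)-O_\tau$. For fixed $\sigma$, Lemma 6(ii) gives $dM=((1+\tau)K_1-I)\,d\beta_\tau$. Thus $M$ is a martingale in $\tau$ that starts at $E[X_1|Z_\sigma]$, and

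$$E|M(\tau,\sigma)|^2=E|M(0,\sigma)|^2+\int_0^\tau E\|(1+u)K_1(u,\sigma)-I\|_2^2\,du. \tag{11}$$

By orthogonality of the estimation error,

$$\frac{E|M(\tau,\sigma)|^2}{(1+\tau)^2}=\frac{E|X_1|^2+\tau nd}{(1+\tau)^2}-E|X_1-m(\tau,\sigma)|^2 .$$

Integrating with Lemma 6(i), and using (4), we find

$$\int_0^1\frac{E|M(\tau,\sigma)|^2}{(1+\tau)^2}\,d\tau=2D_1+2I(Y_1;Z_\sigma).$$

Since $E|M|^2$ is nondecreasing in $\tau$, it follows from (7) that, for $\tau\le\frac12$ and $\sigma\le s$,

$$E|M(\tau,\sigma)|^2=O(sn),\qquad E|M(\tau,0)|^2=O(s^2n). \tag{12}$$

*Step 2: reduction to $F(K)$.* For $\tau\le2^{-6k}$,

$$\begin{aligned}
E\big|H\,E[X_1|Z_\sigma]\big|^2&\overset{(a)}\le E|HM(\tau,\sigma)|^2\\
&\overset{(b)}=E\big|H(m(\tau,\sigma)-m(\tau,0))\big|^2+O\big((\tau s+s^{3/2})n\big)\\
&\overset{(c)}=\int_0^\sigma E\|HK(\tau,u)H\|_2^2\,du+O(2^{-4k}sn).
\end{aligned}$$

Here $(a)$ is Jensen's inequality for the martingale $M$. Step $(b)$ follows from (12) and the identity $M(\tau,\sigma)=M(\tau,0)+(1+\tau)(m(\tau,\sigma)-m(\tau,0))$. Step $(c)$ is Lemma 6(ii) in the variable $\sigma$.

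Lemma 5(i) also gives $E[X_1^TLS]=E\operatorname{tr}LK+O(2^{-6k}n)$ for every $\sigma\le s$. The left side of the lemma is therefore at most

$$\frac{s^2n}2\left(\langle F(K)\rangle+O(2^{-4k})\right). \tag{13}$$

*Step 3: choice of $\tau$.* The integral of $1/\tau$ over $[2^{-7k},2^{-6k}]$ is $k\log2$. By (11) and (12), some $\tau$ in this interval satisfies

$$\big\langle\|(1+\tau)K_1-I\|_2^2\big\rangle=O\left(\frac{sn}{k\tau}\right). \tag{14}$$

Fix this $\tau$, and note that $s\le\tau$. Using $H\succeq I$, Lemma 6(ii) and Lemma 5(i),

$$\big\langle\|K_S\|_2^2\big\rangle\le\frac2s\int_0^sE\|HK_SH\|_2^2\,d\sigma\le\frac2sE\big|E[HS|O_\tau,Z_s]\big|^2=O\left(\frac{\tau n}s\right). \tag{15}$$

*Step 4: large singular values.* The joint covariance is positive semidefinite, so $K=K_1^{1/2}AK_S^{1/2}$ for a contraction $A$. Let $\Pi$ be the spectral projection of $K_1$ for eigenvalues above $2$, and $\Pi'$ that of $K_S$ for eigenvalues above $8$. Hölder's inequality gives

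$$\|\Pi K\|_2^2\le\|\Pi K_1\|_2\|K_S\|_2\le2\|(1+\tau)K_1-I\|_2\,\|K_S\|_2 .$$

By (14), (15) and the Cauchy–Schwarz inequality, $\langle\|\Pi K\|_2^2\rangle=O(k^{-1/2}n)$.

Next, $\|(I-\Pi)K\Pi'\|_2^2\le2\operatorname{tr}(\Pi'K_S)$. The $i$th largest eigenvalue of $K_S$ is at most twice that of $E[XX^T|O_\tau,Z_\sigma]$. Hence Lemma 5(iii) gives $\langle\operatorname{tr}(\Pi'K_S)\rangle=O(\tau n)$.

Consequently, $K'=(I-\Pi)K(I-\Pi')$ has operator norm at most $4$, and

$$\big\langle\|K-K'\|_2^2\big\rangle=O(k^{-1/2}n).$$

For every $\Lambda\in\mathcal K_n$,

$$\|K'-\Lambda\|_2^2\le5\|K'-\Lambda\|_1\le5\|K-\Lambda\|_1+5\sqrt{nd}\,\|K-K'\|_2 .$$

Together with Lemma 3, this shows that $\langle\operatorname{dist}_2(K,\mathcal K_n)^2\rangle=O(k^{-1/4}n)$. Finally, (3) implies

$$F(K)\le\nu(L)+O\left(n^{-1/2}\operatorname{dist}_2(K,\mathcal K_n)+n^{-1}\operatorname{dist}_2(K,\mathcal K_n)^2\right).$$

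Thus $\langle F(K)\rangle\le\nu(L)+O(k^{-1/8})$, and (13) proves the lemma. ∎

By (6), we have $D_3\le\sum_{j=1}^2\int_0^sE|H\,E[X_j|Z_\sigma]|^2d\sigma$. Adding the two bounds of Lemma 4 gives

$$D_3+\tfrac{s^2}2E[S^TLS]\le s^2n\left(\nu(L)+O(k^{-1/8})\right).$$

Substituting this in (5) proves the converse. ∎

## Appendix B: Proof of Theorem 2

Take $\mathcal Q,m,\mathcal L$ from Fact 1. Form a graph on the $d=m|\mathcal Q|$ vertices $(x,a)$. Its edge set $\mathcal E$ consists of $\mathcal L$ and all pairs $\{(x,a),(x,b)\}$ with $a\ne b$. In this appendix, the norms of $n\times n$ matrices are defined with $\operatorname{tr}_n$ in place of $\operatorname{tr}$. Implied constants are computable from $d$ alone.

For projections $P_1,\dots,P_d$ on $\mathbb R^n$, let

$$G(P)=\sum_i\operatorname{tr}_nP_i-2\sum_{\{i,j\}\in\mathcal E}\operatorname{tr}_n(P_iP_j),$$

and let $g$ be the supremum of $G$ over all dimensions and projections.

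1) *A gap for $g$:* With $A_x=\sum_aP_{x,a}$, expanding the squares gives

$$\epsilon:=|\mathcal Q|-G(P)=\sum_x\|A_x-I\|_2^2+2\sum_{\mathcal L}\operatorname{tr}_n(P_{x,a}P_{y,b}).$$

Every term is nonnegative. If the machine halts, then $g=|\mathcal Q|$.

Suppose that it does not halt and that $\epsilon\le1$. Fix $x$ and drop it from the notation. We have

$$\sum_{a\ne b}\|P_bP_a\|_2^2=\operatorname{tr}_n(A^2-A)=O(\epsilon^{1/2}).$$

Assign each eigenvalue of $B=\sum_bbP_b$ to a nearest element of $\{1,\dots,m\}$, and let $(E_a)$ be the resulting spectral measurement. Then

$$\|(I-E_a)P_a\|_2\le2\|(B-aI)P_a\|_2=O(\epsilon^{1/4}).$$

For $b\ne a$, we have $\|E_aP_b\|_2\le\|(I-E_b)P_b\|_2$. The identity

$$E_a-P_a=E_a(I-A)+\sum_{b\ne a}E_aP_b-(I-E_a)P_a$$

therefore gives $\|E_a-P_a\|_2=O(\epsilon^{1/4})$. Applying Fact 1 to the measurements $(E_{x,a})$ yields $\frac12\le\frac\epsilon2+O(\epsilon^{1/4})$. Hence there is a computable rational $\epsilon_0>0$ such that $g\le|\mathcal Q|-\epsilon_0$ when the machine does not halt.

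2) *Construction of $L$:* Number the vertices $1,\dots,d$. Put $c_{ij}=|i^2-j^2|$, and let $\eta\in(0,1)$ be rational. Define

$$L_{ii}=-i^4+\eta^2(1-\deg i),\qquad L_{ij}=\eta\,c_{ij}\ \text{ for }\{i,j\}\in\mathcal E,$$

and set all other entries to zero. Let $\Lambda$ be a projection with $n\times n$ blocks $\Lambda_{ij}$. Since $\operatorname{tr}_n\Lambda_{ii}=\sum_j\|\Lambda_{ij}\|_2^2$,

$$F(\Lambda)=-\sum_{i<j}c_{ij}^2\|\Lambda_{ij}\|_2^2+2\eta\sum_{\{i,j\}\in\mathcal E}c_{ij}\operatorname{tr}_n\Lambda_{ij}+\eta^2\sum_i(1-\deg i)\operatorname{tr}_n\Lambda_{ii}. \tag{16}$$

We claim that

$$\nu(L)=\eta^2g+O(\eta^3). \tag{17}$$

For projections $P_i$, write $B_{ij}=P_i(I-P_j)+(I-P_i)P_j$. Then $\|B_{ij}\|_2^2=\operatorname{tr}_nB_{ij}=\operatorname{tr}_n(P_i+P_j-2P_iP_j)$, so

$$G(P)=\sum_{\{i,j\}\in\mathcal E}\|B_{ij}\|_2^2+\sum_i(1-\deg i)\operatorname{tr}_nP_i. \tag{18}$$

3) *Lower bound:* Let $\Pi=\bigoplus_iP_i$. Let $C$ have blocks $c_{ij}^{-1}I$ on the edges and zero blocks elsewhere. The matrix $\Omega=(I-\Pi)C\Pi-\Pi C(I-\Pi)$ is antisymmetric, so $\Lambda=e^{\eta\Omega}\Pi e^{-\eta\Omega}$ is a projection. Up to $O(\eta^2)$ in operator norm, its diagonal blocks are $P_i$, its blocks on the edges are $\eta B_{ij}/c_{ij}$, and its other blocks are zero. By (16) and (18), $F(\Lambda)=\eta^2G(P)+O(\eta^3)$.

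4) *Upper bound:* It suffices to consider projections with $F(\Lambda)\ge0$. Then (16) forces $\|\Lambda_{ij}\|_2=O(\eta)$ for all $i\ne j$. Let $P_i$ be the spectral projection of $\Lambda_{ii}$ for eigenvalues above $\frac12$. Then

$$\|\Lambda_{ii}-P_i\|_2^2\le\operatorname{tr}_n(\Lambda_{ii}-\Lambda_{ii}^2)=\sum_{j\ne i}\|\Lambda_{ij}\|_2^2=O(\eta^2).$$

For $i\ne j$, the $(i,j)$ block of $\Lambda=\Lambda^2$ and Hölder's inequality now give

$$\|\Lambda_{ij}-P_i\Lambda_{ij}-\Lambda_{ij}P_j\|_1=O(\eta^2).$$

Multiplying by the projections on both sides shows that $P_i\Lambda_{ij}P_j$ and $(I-P_i)\Lambda_{ij}(I-P_j)$ have trace norm $O(\eta^2)$. Hence

$$\operatorname{tr}_n\Lambda_{ij}=\operatorname{tr}_n(B_{ij}^T\Lambda_{ij})+O(\eta^2).$$

Completing the square, each edge contributes at most $\eta^2\|B_{ij}\|_2^2+O(\eta^3)$ to the first two sums in (16). Each non-edge contributes at most zero. By (18), $F(\Lambda)\le\eta^2G(P)+O(\eta^3)$, which proves (17).

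Choose $\eta$ so that the error in (17) is at most $\eta^2\epsilon_0/3$. The theorem then holds with $\nu_1=\eta^2(|\mathcal Q|-\epsilon_0/3)$ and $\nu_0=\eta^2(|\mathcal Q|-2\epsilon_0/3)$. ∎

## Appendix C: Proof of Theorem 3

Given a Turing machine, compute $d,L,\nu_0,\nu_1$ by Theorem 2. With $c$ from Theorem 1, choose $k\ge c$ such that $ck^{-1/8}<(\nu_1-\nu_0)/4$. By Lemma 1(i), convert (1)–(2) into a rational channel with a total power constraint.

By Theorem 1, we can compute rationals $\theta$ and $\gamma>0$ with the following properties.

- If the machine does not halt, then $2C_s(P)-P\le\theta$ for all $P$.
- If it halts, then $2C_s(P)-P>\theta+3\gamma$ for some $P\le d$.

Let $\mathcal P$ be the finite set of positive multiples of $\gamma$ not exceeding $d+\gamma$. Since $C_s$ is nondecreasing, in the halting case some $P\in\mathcal P$ satisfies $2C_s(P)-P>\theta+2\gamma$.

Suppose that an algorithm approximates the secrecy capacity to within $c_0$. Apply it to $m>2c_0/\gamma$ parallel copies of the channel, with power $mP$ for each $P\in\mathcal P$. By Lemma 1(ii), this determines each value $2C_s(P)-P$ with error less than $\gamma$. We could then decide whether the machine halts, which is impossible.

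Suppose that an algorithm lists upper bounds with infimum $C_s(P)$. Run it for all $P\in\mathcal P$, and stop when it has certified $2C_s(P)-P<\theta+\gamma$ for each of them. This procedure stops exactly when the machine does not halt. Running it alongside the machine would again decide the halting problem. ∎

## Appendix D: Complementary Lemmas for the Converse

**Lemma 5.** *In the setting of the converse, let $U$ be generated from $(W,X)$ with fresh randomness, and put $\iota=I(U;X)+D_1+D_2$. Then:*

*(i) $E|E[X|U]|^2\le8\iota$.*

*(ii) $E\|E[X_jX_j^T|U]-I\|_1=O(\sqrt{n\iota}+\iota)$ for $j=1,2$.*

*(iii) The eigenvalues of $E[XX^T|U]$ that exceed $4$ have expected sum $O(\iota)$.*

*Proof.* The average divergence of $P_{Y_j|U}$ from $\mathcal N(0,2I)$ is $I(U;Y_j)+D_j\le\iota$. A law with mean $\mu$ has divergence at least $|\mu|^2/4$ from this Gaussian, which gives (i).

Let $\lambda_i$ be the eigenvalues of $\Sigma_j=E[X_jX_j^T|U]$. The conditional second-moment matrix of $Y_j$ is $\Sigma_j+I$. The maximum-entropy bound therefore gives

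$$E\sum_i\varphi\left(\frac{1+\lambda_i}2\right)\le2\iota,\qquad \varphi(u)=u-1-\log u\ge\tfrac14\min\{|u-1|,(u-1)^2\}.$$

Statement (ii) follows by applying the Cauchy–Schwarz inequality to the eigenvalues with $|\lambda_i-1|\le2$, and the linear bound to the others. The same inequality shows that the $\lambda_i$ exceeding $2$ have expected sum $O(\iota)$. Since $E[XX^T|U]\preceq2(\Sigma_1\oplus\Sigma_2)$, monotonicity of eigenvalues gives (iii). ∎

**Lemma 6.** *Let $E|X|^2<\infty$, let $A$ be a fixed matrix, and let $\Theta_t=tAX+B_t$, where the Brownian motion $B$ is independent of $(X,U)$. Put $m_t=E[X|\Theta_t,U]$. Then:*

*(i) $I(X;\Theta_t|U)=\frac12\int_0^tE|A(X-m_u)|^2du$.*

*(ii) There is a standard Brownian motion $\beta$ such that*

$$d\Theta_t=Am_t\,dt+d\beta_t,\qquad dm_t=\operatorname{Cov}(X,AX|\Theta_t,U)\,d\beta_t .$$

*In particular, for every fixed matrix $C$,*

$$E|C(m_t-m_0)|^2=\int_0^tE\|\operatorname{Cov}(CX,AX|\Theta_u,U)\|_2^2\,du .$$

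*Proof.* Given $U$, the vector $\Theta_t$ is a sufficient statistic for the path up to time $t$. Statement (i) is the theorem of Guo, Shamai and Verdú [21], applied conditionally on $U$. Statement (ii) consists of the innovation representation and the filtering equation for a constant signal [25, Chapters 7 and 8], followed by the Itô isometry. ∎
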